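\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}\newcommand{\rB}{\mathrm B}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\bw}{\mathbf w}
\newcommand{\WW}{\mathbb W}\newcommand{\Hig}{\mathrm{Higgs}}
\newcommand{\red}{\mathrm{red}}\newcommand{\sst}{\mathrm{ss}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
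\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\QCoh}{QCoh}\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IndCoh}{IndCoh}\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Sym}{Sym}

\title[Dolbeault Langlands over the reduced locus]
{The Dolbeault geometric Langlands correspondence for type $A$ groups
over the reduced locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of the Dolbeault geometric Langlands conjecture of
P\u{a}durariu and Toda for $\GL_r$, $\SL_r$ and $\PGL_r$ over the whole locus
of reduced spectral curves. This contains Toda's theorem on spectral curves
which are integral or have type $A$ singularities. The proof needs neither
Hecke operators nor a resolution of the Arinkin sheaf, and the Whittaker
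normalization follows as a corollary. The main observation is that the weight
components of the Arinkin sheaf are maximal Cohen--Macaulay, so that their
supports are determined by line bundles.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Fix a smooth projective curve $C$ of genus $g\geq2$ over an algebraically
closed field $k$ of characteristic zero. Let $G$ be $\GL_r$, $\SL_r$ or
$\PGL_r$ with $r\geq2$. We write $\Hig_G(d)$ for the derived stack of
$G$-Higgs bundles of degree $d\in\pi_1(G)$, and $\rB_G=\rB_{{}^LG}$ for the
Hitchin base. Let $\rB_G^{\red}\subset\rB_G$ be the open locus where the
spectral curve is reduced.

\begin{mainthm}
For every open $\cB\subset\rB_G^{\red}$ and every
$(d,w)\in\pi_1(G)\times Z_G^\vee$, the Arinkin sheaf induces a $\cB$-linear
equivalence
\[
\IndCoh_{\cN}\bigl(\Hig_{{}^LG}(w)^{\sst}\times_{\rB_G}\cB\bigr)_{-d}
\xrightarrow{\ \sim\ }
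\IndL_{\cN}\bigl(\Hig_G(d)\times_{\rB_G}\cB\bigr)_w .
\]
\end{mainthm}

The right-hand side is the limit category with nilpotent singular support,
recalled in Subsection~\ref{sub:limit}. The existence of such an equivalence
over all of $\rB_G$ was conjectured by P\u{a}durariu and Toda~\cite{PT}, who
made precise a proposal of Donagi and Pantev~\cite{DP}.

\subsection{Earlier work}
Over the elliptic locus $\rB_G^{\mathrm{ell}}$, where the spectral curves are
integral, the theorem is due to Arinkin~\cite{Ar} for $\GL_r$; see~\cite{GS}
for $\SL_r/\PGL_r$. Melo, Rapagnetta and Viviani~\cite{MRV} extended Arinkin's
equivalence to fine compactified Jacobians of reduced curves, and a version
for Prym varieties is in~\cite{FHR}. These results involve only simple
sheaves.

Toda proved the theorem for $\GL_2$ in~\cite{T1}. In~\cite{T2} he proved it
for all three groups over $\rB_G^{\mathrm{ell}}\cup\rB_G^A$, where
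$\rB_G^A\subset\rB_G^{\red}$ is the locus of curves with type $A$
singularities. His proof combines the compatibility of Wilson and Hecke
operators, the generation of the limit category by Hecke operators, and the
Whittaker normalization. For the last of these he resolves the Arinkin sheaf
by explicit vector bundles. Both this resolution and the generation statement
use the hypothesis on the singularities.

\subsection{The ingredients of the proof}
Let $G=\GL_r$. Write $X$ for the semistable stack on the left, $Y$ for the
stack on the right, and $\Phi$ for the transform whose kernel is the Arinkin
sheaf $\cP$. We work \'etale locally on $\cB$.
\begin{enumerate}
\item If $M\in Y$ is decomposable, the restriction $\cP_M$ splits into weight
components. Each is maximal Cohen--Macaulay, so line bundles are dense in its
support. Semicontinuity then bounds the weights, whatever the singularities
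are (Proposition~\ref{prop:kernel}).
\item For a fine compactified Jacobian $U\subset Y$, the functor
$\Phi(-)|_U$ has an explicit left adjoint $\Psi$. Applying (1) in both
variables of $\cP$, we show that
$\Hom(\Phi\Psi F,K)=\Hom(F,K|_U)$ for $K$ in the limit category.
\item As $U$ and $F$ vary, the objects $\Psi F$ generate the source of $\Phi$,
and the restrictions to the various $U$ detect zero objects of the limit
category. Together with (2), this shows that $\Phi$ is an equivalence.
\end{enumerate}

The substantial inputs are the existence of $\cP$ and the equivalence
of~\cite{MRV}, both of which are also inputs of~\cite{T2}. We use no result
of~\cite{T2}, only background material from~\cite{T1}, and only definitions
from~\cite{PT}.

Several ideas are borrowed. Toda~\cite{T1,T2} perturbs the stability condition
on an \'etale cover, removes unstable strata by a weight argument, and then
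applies~\cite{MRV}. He also proves a version of Proposition~\ref{prop:conserv}
on the semistable locus, and Section~\ref{sec:SL} follows his reduction to
$\GL_r$. The weight argument for local cohomology is that of
Teleman~\cite{Te} and Halpern-Leistner~\cite{HL}, and our categories $W_q$ are
windows in the sense of~\cite{HLS}. The stability parameters are those of
Esteves~\cite{Es} and Chaudouard--Laumon~\cite{CL}.

\subsection{Notation and conventions}
Functors and fibers $K|_M$ are derived, and coherent complexes are bounded.
Generation means generation under colimits and shifts. A subscript, as in
$\QCoh(Y)_w$, denotes the central weight. Our stacks have affine stabilizers.
Hence quasi-compact push-forwards are continuous and satisfy base change and
the projection formula. On a quasi-compact stack, cohomology has finite
amplitude and perfect complexes are compact~\cite{DG}. For a locally closed
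substack $\cS$, we write $\Gamma_{\cS}(K)$ for the cohomology of $K$ with
supports in $\cS$, computed on any open substack in which $\cS$ is closed.

\section{Preliminaries}
This section collects the known results that we use, and rewrites the
definition of the limit category over the reduced locus.

\subsection{Sheaves on reduced spectral curves}\label{sub:spectral}
Let $\pi\colon S=\mathrm{Tot}(\Omega_C)\to C$ be the projection. The Hitchin
map of $\GL_r$ is the product of a flat lci morphism of classical stacks with
$k[-1]=\operatorname{Spec}k[\epsilon]$, $\deg\epsilon=-1$; see
\cite[Theorem~2.2.4]{BD} and \cite[Section~2.1]{T1}. Spectral curves, moduli
spaces and the Arinkin sheaf are defined on the classical factor, and we pull
them back without changing notation.

Let $\cB$ be \'etale over $\rB_{\GL_r}^{\red}$, and let $\cH\to\cB$ be the base
change of $\Hig_{\GL_r}$. The fiber $\cH_b$ is the stack of rank one
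torsion-free sheaves $E$ on the spectral curve $\cC_b\subset S$. We fix a theta
characteristic and attach to $E$ the Higgs bundle
$\pi_*E\otimes\Omega_C^{(r-1)/2}$. Its degree is
$\deg E:=\chi(E)-\chi(\cO_{\cC_b})$, and its determinant is the norm of $E$
when $E$ is a line bundle. We write $\cH(d)$ for the part of degree $d$.

Let $D\subset\cC_b$ be a subcurve of degree $r_D$ over $C$, with complementary
subcurve $D^c$. Let $E_D$ be the torsion-free quotient of $E$ supported on $D$,
and put
\[
\deg_DE=\chi(E_D)-\chi(\cO_D),\qquad \eta_D=(g-1)r_D(r-r_D).
\]
We have $D\cdot D^c=2\eta_D$ and $\chi(\cO_D)=-(g-1)r_D^2$, so that
\begin{equation}\label{eq:additive}
\deg_DE+\eta_D=\chi(E_D)+(g-1)r\,r_D .
\end{equation}
Thus $E$ is semistable if and only if $\deg_DE\geq(r_D/r)\deg E-\eta_D$ for
all $D$.

The algebra $\End(E)$ embeds in the algebra of functions on the normalization
of $\cC_b$. So it is $k^{n(E)}$, where $n(E)$ is the number of indecomposable
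summands of $E$. The function $n$ is upper semicontinuous.

Let $E_1,E_2$ be rank one torsion-free on nonempty subcurves $D,D^c$. There are
no nonzero maps between them. By Serre duality and Riemann--Roch on $S$, both
$\Ext^*_S(E_1,E_2)$ and $\Ext^*_S(E_2,E_1)$ are concentrated in degree one,
where they are dual to each other and have dimension $2\eta_D>0$. For an
extension
\begin{equation}\label{eq:ext}
0\to E_2\to E\to E_1\to0
\end{equation}
we have $\End(E)\subset\End(E_1)\times\End(E_2)$, and $(1,0)$ lies in $\End(E)$
only if the extension splits. Therefore
\begin{equation}\label{eq:n}
n(E)<n(E_1\oplus E_2)\quad\text{if \eqref{eq:ext} does not split.}
\end{equation}
It follows that simple sheaves are dense in $\cH_b$. Line bundles are dense
among simple sheaves \cite[Section~2.1]{MRV}, so they are dense in $\cH_b$.

We write $\lambda_D$ for the cocharacter of $\mathrm{Aut}(E_1\oplus E_2)$ which
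scales $E_1$ and fixes $E_2$, and $z$ for the scalar cocharacter. The rational
cocharacter $\overline\lambda_D=\lambda_D-(r_D/r)z$ also makes sense for
$\SL_r$ and $\PGL_r$.

\subsection{Limit categories}\label{sub:limit}
Let $Y\subset\Hig_G(d)$ be open, and let $\cU\subset Y$ be a quasi-compact open
substack. Following~\cite{PT}, the category $\mathrm L(\cU)_w$ consists of the
$K\in\Coh(\cU)_w$ such that, for every $\nu\colon B\Gm\to\cU$ with image $x$,
the weights of $\nu^{\mathrm{reg}*}K$ lie in
\begin{equation}\label{eq:PT}
\bigl[\tfrac12c_1(T_x^{<0}),\tfrac12c_1(T_x^{>0})\bigr]
+\tfrac12c_1(\mathfrak g_x)+c_1(\nu^*\delta_w).
\end{equation}
Here $T_x$ is the tangent space, $\mathfrak g_x$ is the Lie algebra of the
stabilizer, and $c_1$ is the sum of the weights. The map
$\nu^{\mathrm{reg}}\colon\mathfrak g_x^\vee[-1]/\Gm\to\cU$ is a quasi-smooth
extension of $\nu$. For $\GL_r$, the class $\delta_w$ is the $(w/r)$-th power of
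the determinant of the universal bundle at a point of $C$. For $\SL_r$ and
$\PGL_r$ it is trivial. The category $\IndL_{\cN}(Y)_w$ is obtained from
$\lim_{\cU}\Ind\mathrm L(\cU)_w$ by imposing nilpotent singular support.

\begin{lemma}\label{lem:W}
Over $\rB_G^{\red}$ we have $\IndCoh_{\cN}=\QCoh$. Moreover, $K\in\Coh(\cU)_w$
belongs to $\mathrm L(\cU)_w$ if and only if it satisfies the following
condition.
\begin{itemize}
\item[(W)] At each $k$-point $M=M_1\oplus M_2$ of $\cU$, with $M_1$ supported on
$D$, the $\overline\lambda_D$-weights of $K|_M$ lie in $[-\eta_D,\eta_D]$.
\end{itemize}
\end{lemma}
\begin{proof}
The identity components of the stabilizers are tori. So $\cN$ is the zero
section, and the first claim follows from~\cite{AG}. Also $\mathfrak g_x$ has
weight zero, so $\nu^{\mathrm{reg}*}K$ and $\nu^*K$ have the same weights by
Lemma~\ref{lem:nakayama}.

After passing to a multiple, $\nu$ is given by a decomposition
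$M=\bigoplus_{j=1}^nM_j$ with weights $\nu_1>\dots>\nu_n$. If $D_j$ is the
support of $M_1\oplus\dots\oplus M_j$, then
\[
\nu=\nu_nz+\sum_{j<n}(\nu_j-\nu_{j+1})\lambda_{D_j},\qquad
\tfrac12c_1(T_x^{>0})=\sum_{j<n}(\nu_j-\nu_{j+1})\eta_{D_j},
\]
and $c_1(T_x^{<0})=-c_1(T_x^{>0})$. Hence the condition \eqref{eq:PT} for $\nu$
follows from the conditions for the $\lambda_{D_j}$, and these are (W).
\end{proof}

\begin{defn}\label{def:good}
An object $K\in\QCoh(Y)_w$ is \emph{admissible} if, for each quasi-compact open
$\cU$, the restriction $K|_{\cU}$ lies in the subcategory of $\QCoh(\cU)_w$
generated by the coherent complexes satisfying (W). A continuous functor
$\Phi\colon\QCoh(X)_{-d}\to\QCoh(Y)_w$ is \emph{good} if:
\begin{itemize}
\item[(a)] it is fully faithful;
\item[(b)] its source is generated by perfect complexes, and it sends perfect
complexes to perfect complexes satisfying (W);
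\item[(c)] its essential image contains every admissible object.
\end{itemize}
\end{defn}

\begin{lemma}\label{lem:good}
Over $\rB_G^{\red}$, a good functor is an equivalence onto $\IndL_{\cN}(Y)_w$.
\end{lemma}
\begin{proof}
By (b), the image lies in $\lim_{\cU}\Ind(\mathrm L(\cU)_w\cap\Perf(\cU))$, hence
in $\IndL_{\cN}(Y)_w$. The canonical functor $\IndCoh(\cU)\to\QCoh(\cU)$ is
continuous, and is the identity on $\Coh(\cU)$ and on
$\IndCoh_{\cN}(\cU)=\QCoh(\cU)$. So every object of $\IndL_{\cN}(Y)_w$ is
admissible.
\end{proof}
This argument applies whether the singular support condition is imposed before
or after ind-completion. The task is thus to show that certain functors are
good.

\subsection{Stability conditions}\label{sub:marked}
We call $\cB$ \emph{marked} if it is affine, and we are given $c\in C$ and
disjoint sections $\sigma_1,\dots,\sigma_r$ of the spectral curve lying over
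$c$. A reduced spectral curve is \'etale over a general $c$, so marked bases
form an \'etale cover of $\rB^{\red}_{\GL_r}$.

Suppose that $\cB$ is marked. A subcurve $D$ of a geometric fiber is determined
by its \emph{type} $I=\{i:\sigma_i\in D\}$, and $|I|=r_D$. We write
$\eta_I,\lambda_I,\deg_I$ for $\eta_D,\lambda_D,\deg_D$, and set
$\deg_IE=+\infty$ if the support of $E$ has no subcurve of type $I$. Unless
stated otherwise, $I$ is a nonempty proper subset of $\{1,\dots,r\}$.

For $q\in\mathbb R^r$ put $q_I=\sum_{i\in I}q_i$ and $|q|=\sum_iq_i$. For
$\alpha\in\mathbb Z^r$, let $\cO(\alpha)$ be the line bundle on $\cH$ with fiber
$\bigotimes_i(E|_{\sigma_i})^{\alpha_i}$ at $E$. It has central weight $|\alpha|$
and $\lambda_I$-weight $\alpha_I$. If $|q|\in\mathbb Z$, we define on $\cH(|q|)$
\[
\beta_q(E)=\max\Bigl(0,\ \max_I\,(q_I-\eta_I-\deg_IE)\Bigr),\qquad
\cH^q=\{\beta_q=0\}.
\]
We use two kinds of parameters.

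For the \emph{constant} parameter $\bw=(w/r,\dots,w/r)$ we have
$\cH^{\bw}=\cH(w)^{\sst}$. This stack has a good moduli space which is
projective over $\cB$~\cite{Si}.

We call $q$ \emph{generic} if $|q|\in\mathbb Z$ and $1,q_1,\dots,q_{r-1}$ are
linearly independent over $\mathbb Q$. The $q_I$ are then non-integral and
distinct modulo $\mathbb Z$, and $\cH^q$ is unchanged if $q$ is replaced by a
nearby rational vector with the same sum. By \eqref{eq:additive} and
\cite[Theorems~A and~B]{Es}, $\cH^q$ is a $\Gm$-gerbe over a proper $\cB$-scheme
whose fibers are fine compactified Jacobians. The gerbe is trivialized by
$\cO(1,0,\dots,0)$. Every simple sheaf is stable for some polarization
\cite[Section~2.1]{MRV}, and stability is an open condition on $q$. So the
$\cH^q$ with $q$ generic cover the locus of simple sheaves.

\subsection{The Arinkin sheaf}
On the locus of pairs $(E,M)\in\cH\times_{\cB}\cH$ in which one sheaf is
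invertible, there is a line bundle with fiber
\begin{equation}\label{eq:poincare}
\det\Gamma(E\otimes M)\otimes\det\Gamma(E)^{-1}\otimes\det\Gamma(M)^{-1}
\otimes\det\Gamma(\cO_{\cC_b}).
\end{equation}

\begin{thm}[{\cite{Ar}, \cite[Section~1.3]{Li}; see \cite[Remark~2.20]{T1}}]
\label{thm:arinkin}
The line bundle \eqref{eq:poincare} extends uniquely to a maximal
Cohen--Macaulay sheaf $\cP$ on the classical truncation of
$\cH\times_{\cB}\cH$. This sheaf is flat over both factors.
\end{thm}

By uniqueness, $\cP$ is symmetric and has central weights $(d,w)$ on
$\cH(w)\times_{\cB}\cH(d)$. By flatness, its restriction $\cP_M$ to
$\cH_b\times\{M\}$ is a maximal Cohen--Macaulay sheaf. For $q$ constant or
generic, we obtain continuous $\cB$-linear functors
\[
\Phi^q\colon\QCoh(\cH^q)_{-d}\to\QCoh(\cH(d))_{|q|},\qquad
A\mapsto p_{2*}(p_1^*A\otimes\cP).
\]

\begin{thm}[{\cite[Theorem~A]{MRV}}]\label{thm:MRV}
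For generic $q,q'$ and $b\in\cB(k)$, the kernel $\cP$ gives an equivalence
$\Coh(\cH^{q'}_b)_{-|q|}\simeq\Coh(\cH^q_b)_{|q'|}$.
\end{thm}
The statement in \cite{MRV} is in degree zero. The other degrees are covered by
the comments which follow it.

\section{Weight estimates}
In this section $\cB$ is marked. We bound the weights of $\cP$ and of the
transforms $\Phi^q(A)$.

\subsection{Stacks of extensions}
Fix a total degree. Let $\cZ_{I,m}$ be the derived stack over $\cB$ of pairs
$(E_1,E_2)$, where $E_1$ has degree $m$ on a subcurve of type $I$, and $E_2$
lives on the complementary subcurve. Let $\cS_{I,m}$ be the derived stack of
extensions \eqref{eq:ext} of such pairs. Quasi-coherent complexes on
$\cZ_{I,m}$ are graded by $\lambda_I$-weight.

The spaces $\Ext^1_S(E_2,E_1)$ form a vector bundle $N$ on $\cZ_{I,m}$, of rank
$2\eta_I$ and weight one. By the computation of Ext groups in
Subsection~\ref{sub:spectral}, the projection
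\[
\rho\colon\cS_{I,m}\to\cZ_{I,m}
\]
is a vector bundle with $\rho_*\cO=\Sym N$. The map $\cS_{I,m}\to\cH$ has
relative tangent complex $\mathrm{RHom}_S(E_2,E_1)=\rho^*N[-1]$, so it is
quasi-smooth. We regard $\cZ_{I,m}$ as the zero section of $\cS_{I,m}$.

\begin{lemma}\label{lem:semicont}
The locus $\{\deg_I\leq m\}$ is closed, and $\cS_{I,m}\to\cH$ is an immersion
with image $\{\deg_I=m\}$.
\end{lemma}
\begin{proof}
Consider the relative Quot scheme over $\cH$ of quotients of $E$ which have
degree $m$ and generic rank one exactly on a subcurve of type $I$. The rank
condition is open and closed, since the generic rank near $\sigma_i$ is the
Euler characteristic of the derived fiber at $\sigma_i$. So this Quot scheme is
proper over $\cH$. Such a quotient is an extension of $E_D$ by a sheaf of finite
length, and every length occurs. Hence the image is $\{\deg_I\leq m\}$.

Over the open locus $\{\deg_I\geq m\}$ all these quotients are torsion-free, so
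the Quot scheme is the classical truncation of $\cS_{I,m}$. There it is proper,
unramified and injective on geometric points, hence a closed immersion.
\end{proof}

\begin{lemma}\label{lem:strata}
Let $q$ be generic. The values of $\beta_q$ form a closed discrete set, and each
$\{\beta_q\leq t\}$ is open and quasi-compact. A positive value is of the form
$t=q_I-\eta_I-m$ for a unique pair $(I,m)$, and
\[
\{\beta_q=t\}=\rho^{-1}\bigl(\cZ_{I,m}\cap\{\beta_q\leq t\}\bigr).
\]
\end{lemma}
We call these loci the \emph{$q$-strata}. Note that $m<q_I-\eta_I$ for each of
them.
\begin{proof}
The claims on the values follow from genericity, and openness follows from
Lemma~\ref{lem:semicont}. A bound on $\beta_q$ bounds the slopes of the
quotients of $E$ from below, which gives quasi-compactness
\cite[Theorem~3.3.7]{HuL}.

For a rank one torsion-free sheaf $F$ on a subcurve of any type $J$, put
$\theta(F)=q_J-(g-1)r|J|-\chi(F)$. This function is additive. By
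\eqref{eq:additive}, $\beta_q(E)$ is its maximum on the torsion-free quotients
of $E$, including $0$ and $E$. Take an extension \eqref{eq:ext} in $\cS_{I,m}$,
so that $\theta(E_1)=t$. Semicontinuity gives
$t\leq\beta_q(E)\leq\beta_q(E_1\oplus E_2)$.

It remains to see that $\beta_q(E)=t$ implies $\beta_q(E_1\oplus E_2)\leq t$. A
torsion-free quotient of $E_1\oplus E_2$ has the form $F_1\oplus E_2/E'$. We have
$\theta(F_1)\leq t$ because $F_1$ is a quotient of $E$, and
$\theta(E_2/E')=\theta(E/E')-t\leq0$.
\end{proof}

\subsection{The weights of the Arinkin sheaf}
\begin{prop}\label{prop:kernel}
Let $M=M_1\oplus M_2$ be a $k$-point of $\cH_b$, where $M_1$ is supported on the
subcurve $D$ of type $I$. Let $\cP_M=\bigoplus_a\cP_{M,a}$ be the decomposition
into $\lambda_I$-weights. Then every $E$ in the support of $\cP_{M,a}$ satisfies
\[
\deg_IE\ \leq\ a\ \leq\ \deg E-\deg_{I^c}E .
\]
\end{prop}
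\begin{proof}
If $E$ is a line bundle, then \eqref{eq:poincare} has weight
$\chi(E\otimes M_1)-\chi(M_1)=\deg(E|_D)$. So both inequalities are equalities at
the line bundles in the support. The sheaf $\cP_{M,a}$ is a summand of a maximal
Cohen--Macaulay sheaf, so its support is a union of irreducible components of
$\cH_b$. Line bundles are therefore dense in the support. Both inequalities are
closed conditions by Lemma~\ref{lem:semicont}.
\end{proof}

\subsection{Local cohomology}
Let $\cZ\subset\cZ_{I,m}$ be open and let $\cS=\rho^{-1}(\cZ)$. For a
quasi-coherent complex $K$ on a neighborhood of $\cS$, put
\[
\mu_{\cS}(K)=\inf\{\lambda_I\text{-weights of }\rho_*(K|_{\cS})\}.
\]
Since $\rho$ is affine, a lower bound on $\mu_{\cS}$ is preserved by colimits and
shifts, and can be checked locally on $\cZ$.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $K$ is coherent, then $\mu_{\cS}(K)$ is the infimum of the
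$\lambda_I$-weights of the fibers $K|_M$ for $M\in\cZ(k)$.
\item If $\mu_{\cS}(K)\geq a$ and $\mu_{\cS}(K')\geq a'$, then
$\mu_{\cS}(K\otimes K')\geq a+a'$.
\item If $\cZ$ is quasi-compact and $\mu_{\cS}(K)\geq-2\eta_I$, then
\[
\Gamma_{\cS}(K)\cong\Gamma\bigl(\cZ,\rho_*(K|_{\cS})\otimes\det N\bigr)[-2\eta_I].
\]
This vanishes if $\mu_{\cS}(K)>-2\eta_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $Q=\rho_*(K|_{\cS})$ is a graded module over the non-negatively
graded algebra $R=\Sym N$. Part (2) follows by computing the tensor product over
$R$ with the bar complex.

For (1), we may assume that $\cZ$ is quasi-compact. As $\cS\to\cH$ is
quasi-smooth, $Q$ is a coherent $R$-module. So its weights are bounded below and
its graded pieces are coherent on $\cZ$. By the Koszul resolution,
$K|_{\cZ}=Q\otimes_R\cO_{\cZ}$ has the same lowest graded piece as $Q$. This piece
has a nonzero fiber at some $k$-point.

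For (3), we use the filtration of local cohomology by the infinitesimal
neighborhoods of $\cS$ \cite[Chapter~9, Section~5]{GR}. For a quasi-smooth
immersion it is locally the pull-back of the pole order filtration at the origin
of an affine space. It gives an exhaustive increasing filtration of
$\Gamma_{\cS}(K)$ with graded pieces
\[
\Gamma(\cZ,\,Q\otimes\det N\otimes\Sym^nN)[-2\eta_I],\qquad n\geq0.
\]
The coefficients have weights at least $\mu_{\cS}(K)+2\eta_I+n$, and only weight
zero contributes to $\Gamma(\cZ,-)$.
\end{proof}

\begin{cor}\label{cor:restrict}
Let $q$ be generic, let $\cU=\{\beta_q<t\}$ with $0<t\leq\infty$, and let
$K\in\QCoh(\cU)$. Suppose that $\mu_{\cS}(K)>-2\eta_I$ for every $q$-stratum
$\cS\subset\cS_{I,m}$ in $\cU$. Then $\Gamma(\cU,K)\to\Gamma(\cH^q,K)$ is an
isomorphism.
\end{cor}
\begin{proof}
Add the strata one at a time and apply Lemma~\ref{lem:local}(3). If $t=\infty$,
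pass to the limit.
\end{proof}

\subsection{The weights of Fourier--Mukai transforms}
Let $\cU\subset\cH$ be open and let $|q|\in\mathbb Z$. We define
$W_q(\cU)\subset\Perf(\cU)_{|q|}$ by requiring that, at each $k$-point of each
$\cZ_{I,m}\cap\cU$, the $\lambda_I$-weights lie in
$[q_I-\eta_I,\,q_I+\eta_I]$. Duality exchanges $W_q$ and $W_{-q}$. For $q=\bw$
the requirement is (W).

From now on we fix $(d,w)$ and write
\[
X=\cH(w)^{\sst},\qquad Y=\cH(d),\qquad
\Phi=\Phi^{\bw}\colon\QCoh(X)_{-d}\to\QCoh(Y)_w .
\]

\begin{prop}\label{prop:window}
For $q$ constant or generic, $\Phi^q$ sends perfect complexes into $W_q$.
\end{prop}
\begin{proof}
Let $A$ be perfect. The complex $\Phi^q(A)$ is coherent because $\cH^q$ has a good
moduli space which is proper over $\cB$. It has finite Tor-amplitude because $\cP$
is flat over the second factor. So it is perfect.

The weight $a$ part of its fiber at $M=M_1\oplus M_2$ is
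$\Gamma(\cH^q_b,A\otimes\cP_{M,a})$. If this is nonzero, the support of $\cP_{M,a}$
contains some $E\in\cH^q_b$. Proposition~\ref{prop:kernel} gives
$q_I-\eta_I\leq a\leq|q|-(q_{I^c}-\eta_I)=q_I+\eta_I$.
\end{proof}

The next proposition says that the upper bound is strict at unstable points.

\begin{prop}\label{prop:strict}
Let $|q|=d$ and $A\in W_{-q}(X)$. Let $M$ be a $k$-point of $\cZ_{I,m}\subset Y$,
where $m<q_I-\eta_I$. Then the $\lambda_I$-weights of $\Phi(A)|_M$ are less than
$\bw_I+\eta_I$.
\end{prop}
\begin{proof}
We may assume that $a=\bw_I+\eta_I$ is an integer. Let $K$ be the push-forward of
$A\otimes\cP_{M,a}$ from $X_b$ to $X$. We must show that $\Gamma(X,K)=0$.

Put $m'=\bw_{I^c}-\eta_I$, so that $\deg_{I^c}\geq m'$ on $X$. By
Proposition~\ref{prop:kernel}, $K$ is supported on the closed substack
$\cS=\cS_{I^c,m'}\cap X$ of $X$. The points of $\cS_{I^c,m'}$ are extensions of two
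sheaves of equal slope, and such an extension is semistable exactly when both
sheaves are. Hence $\cS=\rho^{-1}(\cZ)$, where $\cZ=\cZ_{I^c,m'}\cap X$.

Let $E\in\cZ(k)$, and consider weights for the cocharacter $\lambda_{I^c}$ of
$\mathrm{Aut}(E)$. Those of $A|_E$ are at least $-q_{I^c}-\eta_I$. Since
$\cP_M|_E=\cP_E|_M$, we can apply Proposition~\ref{prop:kernel} with $E$ and $M$
exchanged. It shows that the weights of $\cP_M|_E$ are at least $\deg_{I^c}M$,
which equals $d-m-2\eta_I$ by \eqref{eq:additive}. The push-forward from $X_b$
does not change the set of weights (Lemma~\ref{lem:nakayama}). By
Lemma~\ref{lem:local}(1),
\[
\mu_{\cS}(K)\ \geq\ q_I-m-3\eta_I\ >\ -2\eta_I .
\]
Thus $\Gamma(X,K)=\Gamma_{\cS}(K)=0$ by Lemma~\ref{lem:local}(3).
\end{proof}

\section{The Dolbeault geometric Langlands conjecture for $\GL_r$}
In this section we prove the Main Theorem for $\GL_r$. We keep $\cB$ marked up to
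and including Theorem~\ref{thm:marked}, and $q$ denotes a generic parameter with
$|q|=d$. Put
\[
\WW=\{K\in\QCoh(Y)_w:\ \mu_{\cS_{I,m}}(K)\geq\bw_I-\eta_I\text{ for all }I,m\}.
\]
This subcategory is closed under colimits and shifts. It contains $W_{\bw}(Y)$ by
Lemma~\ref{lem:local}(1).

\subsection{Generation and conservativity}
\begin{lemma}\label{lem:generate}
\begin{enumerate}
\item The categories $W_{-q}(X)$ together generate $\QCoh(X)_{-d}$.
\item The stack $\cH$ is covered by quasi-compact open substacks $\cU$ such that
the line bundles $\cO(\alpha)$ generate $\QCoh(\cU)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde\cH\to\cH$ be the $\Gm^r$-torsor of trivializations of the lines
$E|_{\sigma_i}$. It is the relative spectrum of $\bigoplus_\alpha\cO(\alpha)$. Every
irreducible component of $\cC_b$ contains some $\sigma_i$, so $\widetilde\cH$ has
trivial stabilizers and is an algebraic space. If an open $\cU\subset\cH$ has an
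affine good moduli space, then its preimage in $\widetilde\cH$ is affine by Serre's
criterion \cite[Proposition~3.3]{Al}. So the $\cO(\alpha)$ generate $\QCoh(\cU)$.

(1) By the above, the preimage of $X$ in $\widetilde\cH$ is affine over the good
moduli space of $X$. If $\Theta$ is ample on the latter, the line bundles
$\Theta^n\otimes\cO(\alpha)$ therefore generate $\QCoh(X)$. Those with $|\alpha|=-d$
generate $\QCoh(X)_{-d}$. Since $\eta_I>0$, such a line bundle lies in $W_{-q}(X)$
when $q$ is close to $-\alpha$.

(2) Let $M\in\cH_b(k)$. There is a line bundle $L$ on $\cC_b$ with
$\Gamma(M\otimes L)=0$. Indeed, start with $H^1(M\otimes L)=0$, and repeatedly twist
down by a smooth point at which some section is nonzero. Then $M\otimes L$ is
semistable, as its subsheaves have $\chi\leq0$. The same holds if we replace $L$ by
a line bundle $\cO(\sum a_i\sigma_i)$ of the same multidegree. Thus an automorphism
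of $\cH$ moves $M$ into the semistable locus, and $M$ has an open neighborhood with
an affine good moduli space.
\end{proof}

\begin{prop}\label{prop:conserv}
If $K\in\WW$ vanishes on $\cH^q$ for every generic $q$ with $|q|=d$, then $K=0$.
\end{prop}
\begin{proof}
We show by induction that $K$ vanishes on the open substack
$Y_n=\{n(E)\leq n\}$. The case $n=1$ is the hypothesis. Let $n\geq2$.

The points of $Y_n\setminus Y_{n-1}$ are decomposable. So they are covered by
quasi-compact open substacks $\cZ\subset\cZ_{I,m}\cap Y_n$, each contained in some
$\cU$ as in Lemma~\ref{lem:generate}(2). The $\cO(\alpha)$ generate $\QCoh(\cZ)$,
because push-forward along the immersion $\cZ\to\cU$ is conservative. A
quasi-coherent complex vanishes if its fibers at all field-valued points do. Hence
it suffices to show that $K|_{\cZ}=0$.

Let $\cS$ and $\cS'$ be the two stacks of extensions over $\cZ$, whose quotients have
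type $I$ and $I^c$ respectively. By \eqref{eq:n}, both $\cS\setminus\cZ$ and
$\cS'\setminus\cZ$ lie in $Y_{n-1}$, where $K$ vanishes. Writing
$K(\alpha)=K\otimes\cO(\alpha)$, we obtain
\begin{equation}\label{eq:twosides}
\Gamma_{\cS}(K(\alpha))\cong\Gamma_{\cZ}(K(\alpha))\cong\Gamma_{\cS'}(K(\alpha)).
\end{equation}

Suppose that $Q=\rho_*(K|_{\cS})$ is nonzero. Let $Q_a$ be its lowest graded piece,
so that $a\geq\bw_I-\eta_I$. Choose $\alpha$ with
$\Gamma(\cZ,Q_a(\alpha)\otimes\det N)\neq0$. This forces $\alpha_I=-a-2\eta_I$ and
$|\alpha|=-w$. Then $\mu_{\cS}(K(\alpha))=-2\eta_I$, and Lemma~\ref{lem:local}(3) shows
that $\Gamma_{\cS}(K(\alpha))\neq0$. On the other hand,
\[
\mu_{\cS'}(K(\alpha))\ \geq\ \bw_{I^c}-\eta_I+\alpha_{I^c}\ =\ a-\bw_I+\eta_I\ \geq\ 0,
\]
so the same lemma gives $\Gamma_{\cS'}(K(\alpha))=0$. This contradicts
\eqref{eq:twosides}. Hence $Q=0$, and so $K|_{\cZ}=0$.
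\end{proof}

\subsection{The left adjoints}
Put $U=\cH^q\subset Y$. By Proposition~\ref{prop:window}, we have a functor
\[
\Psi_q\colon\Perf(U)_w\to W_{-q}(X),\qquad
\Psi_q(F)=\bigl(\Phi^q(F^\vee)|_X\bigr)^\vee .
\]
For $A\in\QCoh(X)_{-d}$, the projection formula and the symmetry of $\cP$ give
\begin{equation}\label{eq:adjoint}
\Hom_X(\Psi_qF,A)\cong\Gamma(X\times_{\cB}U,\,A\otimes\cP\otimes F^\vee)
\cong\Hom_U(F,\Phi(A)|_U).
\end{equation}

\begin{prop}\label{prop:adjoint}
The functor $\Psi_q$ is an equivalence, and the unit $F\to\Phi(\Psi_qF)|_U$ is an
isomorphism.
\end{prop}
\begin{proof}
Choose a generic $q'$ with $|q'|=w$ and $\sum_i|q'_i-w/r|<1/(2r)$, and put
$V=\cH^{q'}$. Since $\beta_{\bw}$ takes values in $\frac1r\mathbb Z$, we have
$X=\{\beta_{q'}<1/(2r)\}$.

Let $A,A'\in W_{-q}(X)$. No $q_I$ is an integer, so the $\lambda_I$-weights of
$A^\vee\otimes A'$ are greater than $-2\eta_I$. By Lemma~\ref{lem:local}(1) and
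Corollary~\ref{cor:restrict}, the restriction $W_{-q}(X)\to\Perf(V)_{-d}$ is fully
faithful.

The computation \eqref{eq:adjoint} also shows that $\Psi_q(-)|_V$ is left adjoint to
$\Phi^{q'}(-)|_U\colon\Perf(V)_{-d}\to\Perf(U)_w$. These functors and this adjunction
commute with base change to any $b\in\cB(k)$. On the fibers over $b$ the adjunction
holds for all coherent $A$, so there the unit and counit are isomorphisms by
Theorem~\ref{thm:MRV}. The cones of the unit and counit over $\cB$ are therefore
perfect complexes which vanish on all closed fibers, and so they are zero.

Thus the composite $\Perf(U)_w\to W_{-q}(X)\to\Perf(V)_{-d}$ is an equivalence. Its
second arrow is fully faithful, so $\Psi_q$ is an equivalence. The last assertion
follows because $\Phi(-)|_U$ is its right adjoint.
\end{proof}

\subsection{Proof of the Main Theorem for $\GL_r$}
\begin{thm}\label{thm:marked}
If $\cB$ is marked, then $\Phi$ is an equivalence from $\QCoh(X)_{-d}$ onto $\WW$.
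\end{thm}
\begin{proof}
The image lies in $\WW$ by Lemma~\ref{lem:generate}(1) and
Proposition~\ref{prop:window}. Let $F\in\Perf(U)_w$, where $U=\cH^q$, and let
$K\in\WW$. On each $q$-stratum $\cS$, Proposition~\ref{prop:strict} and
Lemma~\ref{lem:local}(1), (2) give
\[
\mu_{\cS}\bigl((\Phi\Psi_qF)^\vee\otimes K\bigr)
>-(\bw_I+\eta_I)+(\bw_I-\eta_I)=-2\eta_I .
\]
By Corollary~\ref{cor:restrict} and Proposition~\ref{prop:adjoint}, restriction to $U$
followed by composition with the unit is an isomorphism
\begin{equation}\label{eq:main}
\Hom_Y(\Phi\Psi_qF,K)\xrightarrow{\ \sim\ }\Hom_U(F,K|_U).
\end{equation}

Take $K=\Phi(A)$. The composite of
$\Hom(\Psi_qF,A)\to\Hom(\Phi\Psi_qF,\Phi A)$ with \eqref{eq:main} is the isomorphism
\eqref{eq:adjoint}. So the former map is an isomorphism. The objects $\Psi_qF$
generate $\QCoh(X)_{-d}$, by Lemma~\ref{lem:generate}(1) and
Proposition~\ref{prop:adjoint}. As $\Phi$ is continuous, it is fully faithful.

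Let $\Phi^R$ be the right adjoint of $\Phi$. For $K\in\WW$, the cone of
$\Phi\Phi^RK\to K$ lies in $\WW$ and is right orthogonal to the image of $\Phi$. By
\eqref{eq:main} it vanishes on every $U=\cH^q$, since perfect complexes generate
$\QCoh(U)_w$. So it is zero by Proposition~\ref{prop:conserv}.
\end{proof}

\begin{thm}\label{thm:GL}
For every open $\cB\subset\rB_{\GL_r}^{\red}$, the functor $\Phi$ is good. In
particular, the Main Theorem holds for $\GL_r$.
\end{thm}
\begin{proof}
The functor $\Phi$ needs no marking for its definition, and it commutes with \'etale
base change. Any affine scheme \'etale over a marked base is marked. By
Theorem~\ref{thm:marked} and descent, $\Phi$ is fully faithful, and its image consists
of the objects whose pull-backs to all marked bases lie in $\WW$.

Admissible objects have this property. Indeed, the bound on $\mu_{\cS}$ can be checked
over quasi-compact open parts of $\cZ_{I,m}$. There it holds for coherent complexes
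satisfying (W), by Lemma~\ref{lem:local}(1), and it passes to colimits. This proves (a)
and (c) of Definition~\ref{def:good}.

The stack $X$ is the quotient of a quasi-projective derived scheme by a linear group, so
perfect complexes generate $\QCoh(X)$~\cite{BFN}. The rest of (b) is \'etale local, and
is Proposition~\ref{prop:window}. We conclude by Lemma~\ref{lem:good}.
\end{proof}

\subsection{Whittaker normalization}
Let $d=0$, and let $s\colon\cB\to Y$ be the Hitchin section $b\mapsto\cO_{\cC_b}$. The
following statement is \cite[Conjecture~4.4]{T1}. It was proved over
$\rB^A_{\GL_r}$ in~\cite{T2}.

\begin{cor}
We have $\Phi(\cO_X)\cong s_!\cO_{\cB}$. That is, $\Phi(\cO_X)$ corepresents the functor
$\Gamma(\cB,s^*(-))$ on $\IndL_{\cN}(Y)_w$.
\end{cor}
\begin{proof}
By \eqref{eq:poincare}, the pull-back of $\cP$ along $\mathrm{id}\times s$ is trivial.
Hence $\Hom(\Phi\cO_X,\Phi A)=\Gamma(X,A)=\Gamma(\cB,s^*\Phi A)$.
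\end{proof}

\section{The Dolbeault geometric Langlands conjecture for $\SL_r/\PGL_r$}
\label{sec:SL}
In this section we deduce the remaining cases from Theorem~\ref{thm:GL}, by three
applications of the formal Lemma~\ref{lem:transfer}.

\subsection{The moduli stacks}
Let $\cB_0\subset\rB_{\SL_r}^{\red}$ be open. Choose an open
$\cB\subset\rB_{\GL_r}^{\red}$ whose traceless part is $\cB_0$, and put
$\cH_0=\cH\times_{\cB}\cB_0$. This is a classical lci stack.

Let $J$ be the Jacobian of $C$, regarded as the group of degree zero line bundles
trivialized at a fixed point. It acts on $\cH_0$ by tensor product. The map
$\det\colon\cH_0(0)\to J$ is equivariant with respect to multiplication by $r$ on $J$,
so it is flat. Consider
\[
f\colon\cH_0\hookrightarrow\cH,\qquad
i\colon\cK={\det}^{-1}(0)\hookrightarrow\cH_0(0),\qquad
p\colon\cH_0(e)\to\cQ(e)=\cH_0(e)/J .
\]
Since $p$ is a $J$-torsor, $p^*$ has the left adjoint $p_!=p_*[g]$, and $p_*$ has the
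right adjoint $p^!=p^*[g]$.

Condition (W) and admissibility make sense on all these stacks. A coherent complex $K$
satisfies (W) if and only if $p^*K$ does. The functors $f_*$ and $i_*$ preserve (W) by
Lemma~\ref{lem:nakayama}. Hence $f_*$, $i_*$ and $p^*$ preserve admissible objects.
They are also continuous and conservative.

Over $\cB_0$, the stack $\Hig_{\SL_r}$ is the $\Gm$-torsor over $\cK$ of trivializations
of the determinant. The associated line bundle has central weight $r$. The stack
$\Hig_{\PGL_r}(e\bmod r)$ is the $\Gm$-rigidification of $\cQ(e)$. So pull-back gives
equivalences over $\cB_0$
\begin{equation}\label{eq:identify}
\begin{aligned}
\QCoh(\cK)_n&\simeq\QCoh(\Hig_{\SL_r})_{n\bmod r},\\
\QCoh(\Hig_{\PGL_r}(e\bmod r))&\simeq\QCoh(\cQ(e))_0 .
\end{aligned}
\end{equation}
They are compatible with open substacks, semistability, coherence, perfectness and (W).
We may therefore work with $\cK$ and $\cQ(e)$.

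Let $\cP_0$ be the restriction of $\cP$ to $\cH_0\times_{\cB_0}\cH_0$. It is flat over a
factor, with maximal Cohen--Macaulay fibers, so it is maximal Cohen--Macaulay. Let
$\Phi_0$ be the transform with kernel $\cP_0$. Base change gives
$f^*\Phi\cong\Phi_0f^*$, with invertible mate $\Phi f_*\to f_*\Phi_0$. The functor $f^*$
preserves perfect complexes satisfying (W). By Lemma~\ref{lem:transfer}, $\Phi_0$ is good
for all $(d,w)$.

\subsection{Descent of the Arinkin sheaf}
We also write $i$ and $p$ for the maps induced on the first and second factors of a fiber
product over $\cB_0$.

\begin{lemma}\label{lem:descent}
There is a sheaf $\overline\cP$ on $\cK\times_{\cB_0}\cQ(e)$ with
$p^*\overline\cP\cong i^*\cP_0$. The morphism $\gamma\colon p_!\cP_0\to i_*\overline\cP$,
adjoint to the restriction map $\cP_0\to i_*i^*\cP_0\cong p^*i_*\overline\cP$, is an
isomorphism.
\end{lemma}
\begin{proof}
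Let $\cP_J$ be the Poincar\'e bundle on $J\times J$ given by the Deligne pairing, and let
$a$ be the action of $J$ on the second factor. On
$\cH_0(0)\times_{\cB_0}\cH_0(e)\times J$ we have
\begin{equation}\label{eq:equivariance}
a^*\cP_0\cong p_{12}^*\cP_0\otimes p_{13}^*(\det\times\mathrm{id})^*\cP_J .
\end{equation}
Where both spectral sheaves are invertible, this is the identity
$\langle E,M\otimes\pi^*L\rangle\cong\langle E,M\rangle\otimes\langle\mathrm{Nm}\,E,L\rangle$
of Deligne pairings~\cite{De}. The complement of this locus has codimension at least two,
because it is nowhere dense in each fiber and the general spectral curve is smooth. Both
sides are maximal Cohen--Macaulay, so the isomorphism extends.

Since $i$ is a regular immersion and $\cP_0$ is maximal Cohen--Macaulay, $i^*\cP_0$ is a
sheaf. By \eqref{eq:equivariance} we have $a^*i^*\cP_0\cong p_{12}^*i^*\cP_0$. Normalize
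this isomorphism to be the identity over $0\in J$. The failure of the cocycle condition is
an automorphism of a sheaf pulled back along a projection with fiber $J\times J$. It is
constant along $J\times J$, since $H^0(\cO_{J\times J})=k$, and it is the identity at
$(0,0)$. So $i^*\cP_0$ descends to a sheaf $\overline\cP$.

The push-forward of $\cP_J$ to the first factor is $k(0)[-g]$ \cite[Section~13]{Mu}. Base
change and \eqref{eq:equivariance} therefore give
\[
p^*p_!\cP_0\cong\cP_0\otimes{\det}^*k(0)\cong i_*i^*\cP_0\cong p^*i_*\overline\cP .
\]
Thus $p^*\gamma$ is a map between isomorphic coherent sheaves. It is surjective, because
the restriction map factors through it. Hence $p^*\gamma$ is an isomorphism, and so is
$\gamma$.
\end{proof}

\subsection{Proof of the Main Theorem for $\PGL_r$ and $\SL_r$}
\begin{thm}
The transforms with kernel $\overline\cP$,
\[
\Phi'\colon\QCoh(\cK^{\sst})_{-d}\to\QCoh(\cQ(d))_0,\qquad
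\Phi''\colon\QCoh(\cQ(w)^{\sst})_0\to\QCoh(\cK)_w,
\]
are good. In particular, the Main Theorem holds for $\PGL_r$ and $\SL_r$.
\end{thm}
\begin{proof}
The isomorphism $p^*\overline\cP\cong i^*\cP_0$ gives
\[
\Phi_0i_*\cong p^*\Phi',\qquad i^*\Phi_0\cong\Phi''p_* .
\]
Their mates are maps $p_!\Phi_0\to\Phi'i^*$ and $\Phi_0p^!\to i_*\Phi''$. Each is composed
of the unit of $(i^*,i_*)$ and the trace map $p_*\cO[g]\to\cO$. On kernels, each is the
composite
\[
p_!\cP_0\to p_!i_*i^*\cP_0\cong p_!p^*i_*\overline\cP\to i_*\overline\cP,
\]
which is $\gamma$. So both mates are isomorphisms by Lemma~\ref{lem:descent}.

Let $A$ be perfect. Then $i^*\Phi_0(A)$ is perfect and satisfies (W). The same holds for
$p_!\Phi_0(A)$, because $p^*p_!\Phi_0(A)\cong\Phi_0(i_*i^*A)$ and $i_*i^*A$ is perfect.

We now apply Lemma~\ref{lem:transfer}, with $(L,R,L',R')=(i^*,i_*,p_!,p^*)$ for $\Phi'$,
and with $(L,R,L',R')=(p_*,p^!,i^*,i_*)$ for $\Phi''$. It shows that both functors are
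good. They are $\cB_0$-linear by construction. The last assertion follows from
\eqref{eq:identify} and Lemma~\ref{lem:good}.
\end{proof}

\section{Some auxiliary results}
We finish with the two formal lemmas used above.

\begin{lemma}\label{lem:nakayama}
Let $\Lambda$ be a connective commutative dg algebra with $H^0(\Lambda)=k$ and trivial
$\Gm$-action. If $Q$ is a cohomologically bounded above $\Gm$-equivariant
$\Lambda$-module, then $Q$ and $Q\otimes_\Lambda k$ have the same set of weights.

In particular, let $f\colon\mathcal X'\to\mathcal X$ be a base change of a closed
immersion $Z'\to Z$ of derived schemes. For $K\in\Coh(\mathcal X')$ and
$\nu\colon B\Gm\to\mathcal X'$, the complexes $\nu^*K$ and $\nu^*f^*f_*K$ have the same set
of weights.
\end{lemma}
\begin{proof}
The weight components of $Q$ are $\Lambda$-modules, and the top cohomology of each is
unchanged by $\otimes_\Lambda k$. For the second claim, $\nu$ lies over a $k$-point of $Z$.
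If $\operatorname{Spec}\Lambda$ is the fiber of $Z'$ over this point, then
$B\Gm\times_{\mathcal X}\mathcal X'=B\Gm\times\operatorname{Spec}\Lambda$. Apply base change
and the first claim.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\Phi\colon\mathcal A\to\mathcal D$ and $\Phi'\colon\mathcal A'\to\mathcal D'$ be
continuous functors as in Definition~\ref{def:good}, whose sources are categories of sheaves
on quasi-compact stacks. Let $L\colon\mathcal A\to\mathcal A'$ and
$L'\colon\mathcal D\to\mathcal D'$ have continuous conservative right adjoints $R$ and $R'$.
Assume that:
\begin{enumerate}
\item there is an isomorphism $L'\Phi\cong\Phi'L$ whose mate $\Phi R\to R'\Phi'$ is an
isomorphism;
\item if $A$ is perfect, then $LA$ is perfect, and $L'\Phi A$ is perfect and satisfies
\emph{(W)};
\item $R'$ preserves admissible objects.
\end{enumerate}
If $\Phi$ is good, then so is $\Phi'$.
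\end{lemma}
\begin{proof}
Since $R$ is conservative, the objects $LA$ with $A$ perfect are compact generators of
$\mathcal A'$. Every perfect complex is compact, so it lies in their thick closure.
Condition (b) for $\Phi'$ now follows from (1) and (2).

By (1), the map induced by $\Phi'$ on $\Hom(LA,A')$ is the composite
\[
\Hom(LA,A')\cong\Hom(A,RA')\cong\Hom(\Phi A,R'\Phi'A')\cong\Hom(\Phi'LA,\Phi'A').
\]
So $\Phi'$ is fully faithful, and its image is closed under colimits.

Let $K\in\mathcal D'$ be admissible. Then $R'K$ is in the image of $\Phi$ by (3). By (1) and
induction, $(L'R')^nK$ is in the image of $\Phi'$ for all $n\geq1$. Since $R'$ is continuous
and conservative, $K$ is the colimit of its bar resolution by these objects. This proves (c).
\end{proof}

\end{document}
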